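\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newdefinition{rem}{Remark}
\newdefinition{defi}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{frontmatter}

\title{Non integrability of the collinear $n$ body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all $n\geq 3$ and all positive masses, every meromorphic first integral of the collinear $n$ body problem is functionally dependent on the energy and the momentum. This contains Combot's theorem that the collinear $3$ and $4$ body problems are not meromorphically integrable. The proof follows escaping solutions around a complex binary collision. It needs one residue and Kronecker's density theorem, and uses no central configuration, no differential Galois theory and no computer.
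\end{abstract}

\end{frontmatter}

\section{Introduction}

The motion of $n$ bodies of masses $m_1,\dots,m_n>0$ on a line is governed by the Hamiltonian
$$H=\sum_{j=1}^n \frac{p_j^2}{2m_j}+V_{n,1}(q),\qquad V_{n,1}(q)=\sum_{1\leq j<l\leq n}\frac{m_jm_l}{q_j-q_l}.$$
For $q_1<\dots<q_n$ this is Newtonian attraction. Other orders of the bodies are obtained by relabelling, and the opposite sign of the potential by $(q,p)\mapsto(-q,-p)$. The momentum $P=p_1+\dots+p_n$ is a second first integral besides $H$. For any vector $z$ we write $z_{jl}=z_j-z_l$, and we put
$$\Omega=\{q\in\C^n,\;\; q_{jl}\neq 0\hbox{ for all } j<l\}.$$

The search for further integrals of the $n$ body problem goes back to Bruns \cite{bruns}, who excluded algebraic ones for three bodies in space (see also \cite{julliard}). Meromorphic integrals are usually studied through the variational equations of a particular orbit, following Ziglin \cite{ziglin} and Morales, Ramis and Sim\'o \cite{mrs}. In the plane this method settles non integrability for every $n$ \cite{combot,mpc}. On the line it is much harder to apply, because the first order test fails for some masses. The case $n=3$ is treated in \cite{shibayama,bcs,combot}. The case $n=4$ is due to Combot \cite{combot}, whose paper is the closest to ours. He bounds the Hessian at the real central configuration with real algebraic geometry software, and then eliminates the remaining eigenvalues with variational equations up to order $5$, the last case taking a week of computation. We know of no earlier result for $n\geq 5$ and arbitrary masses.

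We use the same class of first integrals as \cite{combot,note}.

\begin{defi}
A meromorphic first integral is a meromorphic function $f$ of $(q,p)\in\Omega\times\C^n$ with $\{H,f\}=0$. Nothing is assumed about $f$ at collisions or at infinity. The potential $V_{n,1}$ is meromorphically integrable if there are $n$ such functions, functionally independent and in involution.
\end{defi}

Our results are as follows.

\begin{thm}\label{main}
Let $n\geq 3$ and $m_1,\dots,m_n>0$. Every meromorphic first integral $f$ of the collinear $n$ body problem satisfies $df\wedge dH\wedge dP=0$.
\end{thm}

\begin{cor}\label{cor}
For all $n\geq 3$ and all positive masses, $V_{n,1}$ is not meromorphically integrable, either before or after reduction by translations. In particular this holds for $V_{3,1}$ and $V_{4,1}$.
\end{cor}

Indeed, in both cases integrability would give at least three independent first integrals of $H$. The cases $n=3,4$ are the non integrability theorems of \cite{combot}. That paper also describes the masses for which the variational equations of the real homothetic orbit pass the Galois test up to a given order. We never use this orbit, and we do not reprove those complements.

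The proof goes as follows. An escaping solution is determined by an asymptotic position $x$ and an asymptotic velocity $v$, so a first integral becomes a function $\Phi(x,v)$. Going around a binary collision in complex time translates $x$, up to a small error, and we show that this translation is an exact period of $\Phi$. Three bodies give three periods in one plane, and in general they generate a dense subgroup. Hence $\Phi$ depends on $v$ only. But the same loop moves $v$, at second order, in $n-2$ independent directions, which leaves room for two first integrals only.

The asymptotic data $(x,v)$ are those of Chazy \cite{chazy}; see \cite{dmmy} for a modern treatment and for perturbation theory near infinity. The idea that branching of a perturbation series obstructs single valued integrals is found in Kozlov \cite{kozlov}, and the use of dense branching is the principle of Kruskal's poly-Painlev\'e test \cite{kruskal}. The limit in Lemma \ref{periods} is modelled on the conjugation by high iterates of a parabolic germ used by Shcherbakov and Nakai, see \cite{nakai}. No result of these papers is needed below. Apart from standard facts on holomorphic maps and differential equations, we only use the following theorem.

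\begin{thm}[Kronecker, {\cite[Ch.~XXIII]{hw}}]\label{kron}
If the real numbers $1,\theta_1,\theta_2$ are linearly independent over $\mathbb{Q}$, then $\mathbb{Z}^2+\mathbb{Z}(\theta_1,\theta_2)$ is dense in $\R^2$.
\end{thm}

\section{The collinear problem near infinity}

\subsection{Asymptotic data}

Let $e_1,\dots,e_n$ be the standard basis of $\C^n$. The equations of motion are $\ddot q=F(q)$, where
$$F(q)=\sum_{j<l}\frac{u_{jl}}{(q_j-q_l)^2},\qquad u_{jl}=m_le_j-m_je_l .$$
It is convenient to introduce a parameter and to study
\begin{equation}\label{eqeps}
\ddot q=\eps F(q).
\end{equation}
We denote by $S_T$ the sector $|t|>T$, $|\arg t|<3\pi$ of the Riemann surface of $\log t$.

\begin{lem}\label{chazy}
Let $K$ be a relatively compact open subset of $\C^n\times\Omega\times\C$. For $T$ large, equation \eqref{eqeps} has a solution $Q(t;x,v,\eps)$, holomorphic on $S_T\times K$, such that uniformly
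$$Q(t;x,v,\eps)=x+tv-\eps F(v)\log t+O\left(\frac{\log|t|}{|t|}\right).$$
It is the only solution equal to $x+tv-\eps F(v)\log t+o(1)$ for real $t\to+\infty$.
\end{lem}

\begin{proof}
Put $q=x+tv-\eps F(v)\log t+y$. Since $F$ is homogeneous of degree $-2$, the equation becomes $\ddot y=t^{-2}R(t,y)$ with
$$R(t,y)=\eps F\left(v+\frac{x-\eps F(v)\log t+y}{t}\right)-\eps F(v).$$
There is a constant $C$ such that for $T$ large, $t\in S_T$ and $|y|,|\tilde y|\leq 1$,
$$|R(t,y)|\leq C\frac{\log|t|}{|t|},\qquad |R(t,y)-R(t,\tilde y)|\leq C\frac{|y-\tilde y|}{|t|}.$$
Integrating along the ray through $t$, define
$$(\mathcal{T}y)(t)=\int_t^\infty\frac{s-t}{s^2}R(s,y(s))\,ds=\int_1^\infty\frac{\sigma-1}{\sigma^2}R(\sigma t,y(\sigma t))\,d\sigma .$$
Then $|\mathcal{T}y(t)|\leq C(1+\log|t|)/|t|$, and $\mathcal{T}$ has Lipschitz constant $C/T$ for the supremum norm. So for $T$ large, $\mathcal{T}$ is a contraction of the closed unit ball of bounded holomorphic maps on $S_T\times K$. Its fixed point gives $Q$.

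If $y$ is any solution tending to $0$ as $t\to+\infty$, then $y-\mathcal{T}y$ is affine in $t$ and tends to $0$. Thus $y$ is a fixed point of the same contraction on a real half line, which proves uniqueness.
\end{proof}

Uniqueness gives $Q(t;x,v,0)=x+tv$. It also gives, for $s\in\R$, $k>0$ and large real $t$,
\begin{align}
Q(t+s;x,v,1)&=Q(t;x+sv,v,1),\label{shift}\\
Q(e^{2\pi i}t;x,v,1)&=Q(t;x-2\pi iF(v),v,1),\label{turn}\\
k\,Q(t/k;x,v,1/k)&=Q(t;kx+F(v)\log k,v,1),\label{scale}
\end{align}
because in each line both sides solve $\ddot q=F(q)$ and have the same asymptotics.

\subsection{First integrals}

Let $f$ be a meromorphic first integral, written as a function of $(q,\dot q)$. On a relatively compact open set of data $(x,v)$ and for $t$ large, the holomorphic map $(x,v)\mapsto(Q,\dot Q)(t;x,v,1)$ is injective, since a solution determines its asymptotics. It is therefore a biholomorphism onto an open subset of $\C^{2n}$, and
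$$\Phi(x,v)=f\big(Q(t;x,v,1),\dot Q(t;x,v,1)\big)$$
is meromorphic. This expression does not depend on $t$, so $\Phi$ is meromorphic on the whole connected manifold $\C^n\times\Omega$.

The function $f$ is single valued and constant along solutions in complex time. So $\Phi$ takes the same value on the data of two solutions which are analytic continuations of each other. In particular \eqref{shift} and \eqref{turn} give
\begin{equation}\label{inv}
\Phi(x+sv,v)=\Phi(x,v)\quad(s\in\R),\qquad \Phi(x+2\pi iF(v),v)=\Phi(x,v).
\end{equation}
Here and below, such identities are identities between meromorphic functions, in which $\Phi$ is composed with local biholomorphisms. Hence if $\Phi$ is holomorphic at one of the two points, it is holomorphic at the other.

\section{Monodromy around a binary collision}

In the free motion $x+tv$, the bodies $j<l$ collide at the complex time $t_{jl}=-x_{jl}/v_{jl}$. We say that $(x,v)\in\C^n\times\Omega$ \emph{isolates} the pair $(j,l)$ if $t_{jl}$ differs from the collision times of all other pairs. We put
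$$a_{jl}(v)=\frac{u_{jl}}{v_{jl}^2},\qquad\hbox{so that}\quad F(v)=\sum_{j<l}a_{jl}(v).$$

\begin{lem}\label{loop}
Assume that $(x^0,v^0)$ isolates $(j,l)$. There are holomorphic functions $x',v'$ of $(x,v,\eps)$ near $(x^0,v^0,0)$ such that $Q(\cdot\,;x',v',\eps)$ is an analytic continuation of $Q(\cdot\,;x,v,\eps)$ and
\begin{equation}\label{jump}
x'=x+2\pi i\,\eps\,a_{jl}(v)+O(\eps^2),\qquad v'=v+\eps^2b(x,v)+O(\eps^3).
\end{equation}
If $(j,l)=(1,2)$, the components of $b$ of index $r\geq3$ are
\begin{equation}\label{eqb}
b_r=-\frac{2\pi i\,m_1m_2}{v_{12}\,v_{1r}\,v_{2r}\,d_r^2},\qquad d_r=x_{1r}+t_{12}v_{1r}.
\end{equation}
\end{lem}

\begin{proof}
Fix a large real $t_0$ and a loop $\gamma$ based at $t_0$ which avoids the collision times of $(x^0,v^0)$, with winding number $-1$ around $t_{jl}$ and $0$ around the others. For $\eps=0$ the solution $x+tv$ is single valued and stays in $\Omega$ along $\gamma$. So for $(x,v,\eps)$ near $(x^0,v^0,0)$, the solution $Q$ can be continued along $\gamma$, holomorphically in the parameters. We mark the result of this continuation by an exponent $\gamma$.

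The map $(x,v)\mapsto(Q,\dot Q)(t_0)$ equals $(x+t_0v,v)$ when $\eps=0$. By the implicit function theorem,
\begin{equation}\label{match}
Q^\gamma(t;x,v,\eps)=Q(t;x',v',\eps)
\end{equation}
for some holomorphic $x'=x+\eps x^{(1)}+\cdots$ and $v'=v+\eps v^{(1)}+\eps^2b+\cdots$.

Now expand $Q=x+tv+\eps Y+\eps^2Z+\cdots$. Equation \eqref{eqeps} gives
$$\ddot Y=F(x+tv)=\sum_{r<s}\frac{a_{rs}}{(t-t_{rs})^2},\qquad \ddot Z=DF(x+tv)\,Y .$$
By Lemma \ref{chazy} and Cauchy's formula in $\eps$, we have $Y+F(v)\log t\to0$ as $t\to+\infty$. Hence
$$Y=-\sum_{r<s}a_{rs}\log(t-t_{rs}),\qquad Y^\gamma=Y+2\pi i\,a_{jl}.$$
At order $\eps$, equation \eqref{match} reads $Y^\gamma=Y+x^{(1)}+tv^{(1)}$. So $x^{(1)}=2\pi i\,a_{jl}$ and $v^{(1)}=0$, which proves \eqref{jump}.

To compute $b$, consider the matrix $A=\partial\dot Y/\partial x$. It is rational in $t$, and $\dot A=DF(x+tv)$. The time derivative of \eqref{match}, at order $\eps^2$, reads
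$$\dot Z^\gamma=\dot Z+Ax^{(1)}+b .$$
Thus $b$ is the increment of $\dot Z-AY$ along $\gamma$. The derivative of $\dot Z-AY$ is $-A\dot Y$, so
$$b=-\oint_\gamma A\,\dot Y\,dt .$$
Take $(j,l)=(1,2)$ and $r\geq 3$. The row $A_r$ of $A$ has poles only at collision times of the body $r$, so it is regular at $t_{12}$, where $\dot Y$ has a simple pole with residue $-a_{12}$. Therefore $b_r=-2\pi i\,A_r(t_{12})\,a_{12}$. Moreover
$$\dot Y_r=\frac{m_1}{v_{1r}(x_{1r}+tv_{1r})}+\frac{m_2}{v_{2r}(x_{2r}+tv_{2r})}+(\hbox{terms free of }x_1,x_2),$$
and both $x_{1r}+tv_{1r}$ and $x_{2r}+tv_{2r}$ equal $d_r$ at $t=t_{12}$. As $a_{12}=(m_2e_1-m_1e_2)/v_{12}^2$, we obtain
$$A_r(t_{12})\,a_{12}=\frac{m_1m_2}{v_{12}^2\,d_r^2}\left(\frac1{v_{2r}}-\frac1{v_{1r}}\right)=\frac{m_1m_2}{v_{12}\,v_{1r}\,v_{2r}\,d_r^2}.\qedhere$$
\end{proof}

Take $\eps=1/k$ with $k$ a large integer. The rescaling \eqref{scale} turns the two solutions of Lemma \ref{loop} into solutions of $\ddot q=F(q)$, which are still continuations of each other. So for $(x,v)$ in a neighbourhood of $(x^0,v^0)$ independent of $k$,
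\begin{equation}\label{key}
\Phi\big(kx'+F(v')\log k,\;v'\big)=\Phi\big(kx+F(v)\log k,\;v\big).
\end{equation}

\section{Non integrability}

\subsection{Periods}

By \eqref{inv}, the sum of the vectors $2\pi i\,a_{jl}(v)$ is a period of $\Phi(\cdot,v)$. We first show that each of them is a period.

\begin{lem}\label{periods}
For all $j<l$ we have $\Phi(\xi+2\pi i\,a_{jl}(v),v)=\Phi(\xi,v)$ on $\C^n\times\Omega$.
\end{lem}

\begin{proof}
There exists $v^0\in\Omega$ such that $(2\pi iF(v^0),v^0)$ isolates $(j,l)$. Indeed, put $x=2\pi iF(v)$ and let $v_{jl}\to0$, the other differences staying away from $0$. Then $t_{jl}\sim-2\pi i(m_j+m_l)v_{jl}^{-3}$, while all other collision times are $O(v_{jl}^{-2})$.

Fix $v$ near $v^0$ and $\xi\in\C^n$ such that $\Phi$ is holomorphic at $(\xi,v)$ and at $(\xi+2\pi i\,a_{jl}(v),v)$. For a large integer $k$, define $x$ by
$$kx+F(v)\log k=\xi+2\pi ik\,F(v).$$
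As $k\to\infty$ we have $x\to2\pi iF(v)$, so \eqref{key} applies. We subtract $k$ times the period $2\pi iF(v')$ on its left side, and $k$ times the period $2\pi iF(v)$ on its right side. This gives $\Phi(\xi',v')=\Phi(\xi,v)$, where
$$\xi'=\xi+k(x'-x)+(\log k-2\pi ik)\big(F(v')-F(v)\big).$$
By \eqref{jump}, $v'=v+O(k^{-2})$ and $\xi'=\xi+2\pi i\,a_{jl}(v)+O(k^{-1})$. Letting $k\to\infty$ proves the identity on a nonempty open set, and hence everywhere.
\end{proof}

\subsection{Density of the periods}

\begin{lem}\label{dense}
The function $\Phi$ does not depend on $x$.
\end{lem}

\begin{proof}
Let $j<l<r$. From $m_lu_{jr}=m_ru_{jl}+m_ju_{lr}$ we get
$$a_{jr}=\theta_1a_{jl}+\theta_2a_{lr},\qquad \theta_1=\frac{m_r\,v_{jl}^2}{m_l\,v_{jr}^2},\quad\theta_2=\frac{m_j\,v_{lr}^2}{m_l\,v_{jr}^2}.$$
The polynomials $v_{jl}^2,v_{lr}^2,v_{jr}^2$ are linearly independent. So each nontrivial rational relation between $1,\theta_1,\theta_2$ holds only on a set of measure zero of real vectors $v$. By Theorem \ref{kron}, for almost every real $v$ the group generated by $a_{jl},a_{lr},a_{jr}$ is dense in the real plane $\Pi=\R u_{jl}+\R u_{lr}$.

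A proper analytic subset cannot contain all the real points of $\C^n\times\Omega$. We can thus choose a polydisc with real centre on which $\Phi$ is holomorphic. Let $(x,v)$ be in this polydisc, with $v$ real and as above. By Lemma \ref{periods} and continuity, $\Phi(x+2\pi iw,v)=\Phi(x,v)$ for all small $w\in\Pi$. So $\partial_x\Phi$ vanishes on $\Pi$ at $(x,v)$. By continuity this holds at all points of the polydisc with $v$ real, and then identically by analyticity.

Since $n\geq3$, every pair belongs to a triple. Hence $\partial_x\Phi$ vanishes on all the $u_{jl}$, which span the hyperplane $\sum m_jx_j=0$. By \eqref{inv} it also vanishes on $v$, which is outside this hyperplane when $\sum m_jv_j\neq0$. Thus $\partial_x\Phi=0$.
\end{proof}

\subsection{Asymptotic velocities}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{dense}, the first integrals $f,H,P$ correspond to three meromorphic functions $\phi_1,\phi_2,\phi_3$ of $v$ alone. Fix $v\in\Omega$ where they are holomorphic, and let $x$ be any point such that $(x,v)$ isolates $(1,2)$. Equation \eqref{key} becomes
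$$\phi_\nu\big(v+k^{-2}b(x,v)+O(k^{-3})\big)=\phi_\nu(v),\qquad \nu=1,2,3.$$
Letting $k\to\infty$ gives $d\phi_\nu(v)\cdot b(x,v)=0$.

Keep $x_1,x_2$ fixed. By \eqref{eqb}, for $r\geq3$ the component $b_r$ is a nonconstant function of $x_r$ alone. So $(b_3,\dots,b_n)$ fills an open subset of $\C^{n-2}$ as $x$ varies, and the vectors $b(x,v)$ span a space of dimension at least $n-2$. The three linear forms $d\phi_\nu(v)$ on $\C^n$ vanish on this space, so they are linearly dependent.

The data $(x,v)$ are local coordinates on a nonempty open subset of the phase space. Therefore $df\wedge dH\wedge dP$ vanishes on this subset, and hence on the connected manifold $\Omega\times\C^n$.
\end{proof}

\begin{rem}
The function $f$ was only evaluated along solutions whose mutual distances are large: of order $|t|$ in \eqref{inv}, and at least of order $k$ in \eqref{key}. So Theorem \ref{main} still holds if $f$ is only assumed meromorphic on the region where $|q_{jl}|>\rho$ for all $j<l$, however large $\rho$ is.
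\end{rem}

\end{document}
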